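# Singular minimizers and three-dimensional regularity for the Alt–Phillips problem with negative exponents

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For $\gamma\in(-2,0)$, consider nonnegative minimizers of
$$J_\gamma(u)=\int |\nabla u|^2+u^\gamma\mathbf 1_{\{u>0\}} .$$
Set
$$\beta=\frac2{2-\gamma},\qquad s=\beta\gamma\in(-1,0),\qquad \delta=1+s\in(0,1).$$
A *minimizing cone* is a nonzero $\beta$-homogeneous function that minimizes $J_\gamma$ in every ball. It is *flat* if it equals $\beta^{-\beta}(\mathbf x\cdot e)_+^\beta$ for a unit vector $e$.

Let $d^*(\gamma)\le\infty$ be the first dimension containing a non-flat minimizing cone. The free boundary of a minimizer in $\mathbb R^d$ is smooth outside a closed singular set. This set is empty if $d<d^*$, and otherwise has dimension at most $d-d^*$ [DS1, CT].

**Previous results.**

- De Silva and Savin proved $d^*(\gamma)\ge3$ [DS1]. By compactness they obtained $d^*\ge8$ for $\gamma$ near $-2$ and $d^*\geq5$ for $\gamma$ near $0$ [DS2].
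- Carducci and Tortone derived the stability inequality and excluded axially symmetric singular cones for $d\le6$ [CT].
- For $\gamma=0$, it is now known that $d^*=7$ [CJK, JS, DJ, O].
- For positive exponents, Fernández-Real proved regularity in $\mathbb R^3$ when $0<\gamma\le2/3$ [FR]. Singular minimizers were found in [SY, CT2].

For negative exponents, to our knowledge, no singular minimizer was known in any dimension. Regularity in $\mathbb R^3$ was open except near the two endpoints. We settle both questions in the whole range.

**Theorem A.** For every $\gamma\in(-2,0)$ there is a minimizing cone in $\mathbb R^8=\mathbb R^k\times\mathbb R^l$ with positivity set $\{(\mathbf y,\mathbf z):|\mathbf z|^2<T|\mathbf y|^2\}$ for some $T=T(\gamma)>0$. Here $(k,l)=(5,3)$ if $\gamma\le-2/9$, and $(k,l)=(6,2)$ otherwise.

**Theorem B.** For every $\gamma\in(-2,0)$, every minimizing cone in $\mathbb R^3$ is flat.

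**Corollary.** For all $\gamma\in(-2,0)$,
$$4\le d^*(\gamma)\le8 .$$
In particular, minimizing free boundaries in $\mathbb R^3$ are smooth. For $\gamma$ near $-2$ we have $d^*(\gamma)=8$, and the bound $d-8$ on the dimension of the singular set is sharp.

The last assertion follows from [DS2], Theorem A, and the fact that cylinders over minimizers are minimizers. Thus eight is the smallest dimension in which singular cones exist for all negative exponents. We do not determine $d^*(\gamma)$ exactly for the remaining $\gamma$.

**Method.** We follow the viewpoint of Farah [F], which builds on [DS1]. In the variable $w=\beta u^{1/\beta}$, the energy is a constant multiple of
$$\mathcal E(w)=\int_{\{w>0\}}w^s(|\nabla w|^2+1),$$
and the equation takes the form $w\Delta w=h(\nabla w)$:
$$\mathcal L[w]:=\Delta w+\frac s2\,\frac{|\nabla w|^2-1}{w}=0 .$$
This equation is invariant under $w_\lambda=\lambda w(\cdot/\lambda)$. A barrier must have slope exactly one on its free boundary, and its sign is decided at the next order, where curvature enters.

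In [F], local barriers of this kind show that free boundaries converge to minimal surfaces. We construct global ones, whose rescalings foliate both sides of a cone. Minimality then follows by a subcalibration argument in the spirit of [BDG, DP, DJ] and [DS1, Proposition 4.4].

For Theorem B, we combine the Gauss–Bonnet idea of [CJK] with weighted identities for $(1-|\nabla w|^2)/2w$, which extends the next-order coefficient into the positive phase.

## 2. The cone

Write $y=|\mathbf y|$ and $z=|\mathbf z|$. We distinguish two cases.

- **Case I:** $\delta\le4/5$ (that is, $\gamma\le-2/9$), with $(k,l)=(5,3)$.
- **Case II:** $\delta>4/5$, with $(k,l)=(6,2)$.

We seek $w=yF(x)$ with $x=z^2/y^2$. Put $D=4x(1+x)$. Then $yF\,\mathcal L[w]=Q-s/2$, where
$$Q=D\Big(FF''+\frac s2F'^2\Big)+\big(2l-(2k-4+2s)x\big)FF'+\Big(k-1+\frac s2\Big)F^2 .$$

For $A\in\{1,5\}$ define
$$\omega=-\frac F{F'},\quad \psi=\frac{F''}{F'},\quad \chi_A=(x+A)\psi-1,\quad n=2l+4+(12-2k-2s)x,$$
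$$h_A=\delta D-n\omega+(x+A)\big[2(l+s)-2(k-2-s)x-(2-s)\omega\big].$$
Differentiation gives $\omega'=-1-\omega\psi$ and
$$\frac{(x+A)Q'}{F'^2}=-D\omega\chi_A'+(\delta D-n\omega-D\omega\psi)\chi_A+h_A. \tag{1}$$
At a point where $\chi_A=0$, the derivative $h_A'$ is as follows.

| | Case I | Case II |
|---|---|---|
| $h_5'$ | $s\left(11+9x+\frac{10\omega}{x+5}\right)$ | $-14+11s+(9s-6)x+\frac{(8+10s)\omega}{x+5}$ |
| $h_1'$ | $16+7s+9sx+\frac{(8+2s)\omega}{x+1}$ | $10+7s+(9s-6)x+\frac{(8+2s)\omega}{x+1}$ |

**Lemma 1.** There are $T>0$ and $F\in C^{1,1}[0,T]$, analytic on $[0,T)$, such that
$$Q=\frac s2,\quad F'<0,\quad F(T)=0,\quad D(T)F'(T)^2=1,\quad \frac1{x+5}<\psi<\frac1{x+1}.$$
With $a=T/(1+T)$, we have
$$6a\ge l-1+\delta\Big(1+\frac{2T}{T+5}\Big). \tag{2}$$
In Case I, $1/2\le T<6/5$, and $T>1$ implies $s>-3/5$. In Case II, $3/7\le T<3/4$.

*Proof.* Given $\omega_0>0$, the equation $Q=\text{const}$ has an analytic solution near $0$ with $F(0)=1$ and $\omega(0)=\omega_0$, depending analytically on $\omega_0$. Indeed, the equation has the form $xF''+\frac l2F'=R$, where $F'$ enters $R$ only in terms containing a factor $x$. The contraction principle therefore applies on a small complex disc to $F'(x)=\int_0^1v^{l/2-1}R(vx)\,dv$.

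Evaluating $Q'=0$ at $0$ gives
$$\omega_0=\frac{2(l+s)}{2-s+(2l+4)\psi(0)}. \tag{3}$$
We use Ważewski's shooting method, with parameter $\psi(0)\in[1/5,1]$.

While $\omega>0$ and $\psi$ stays in the strip $\frac1{x+5}\le\psi\le\frac1{x+1}$, we have $\omega'\le-1$, so $x+\omega\le\omega_0$. By (3):

- in Case I, $\omega_0\le(3+s)/2$, so $|s|x<1$;
- in Case II, $\omega_0\le\frac59(2+s)$, so $(6-9s)x\le8$.

The table then shows that $h_5'<0$ on the lower side of the strip and $h_1'>0$ on the upper side.

Suppose a solution starting inside the strip first meets a side $\chi_A=0$ at a point where $\omega>0$. The crossing is transversal. Otherwise (1) would give $D\omega\chi_A''=h_A'$ there, which would place the solution outside the strip just before the contact. Hence the parameters in $(1/5,1)$ exiting through the two sides form disjoint open sets.

Both sets are nonempty. If $\chi_A(0)=0$, differentiating (1) gives $(2l+8)\omega_0\chi_A'(0)=h_A'(0)$. So the two extreme solutions exit immediately through their respective sides, and nearby solutions exit through the same sides.

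By connectedness, some solution stays in the open strip until $\omega$ reaches zero, at some $T\le\omega_0$. Since $\psi$ is bounded, $F\in C^{1,1}[0,T]$, $F'(T)<0$ and $F(T)=0$. Thus $Q=\frac s2D(T)F'(T)^2$, and we normalize by multiplying $F$ by a positive constant.

If $h_5(T)>0$, then (1) gives $\chi_5'\ge c/(T-x)$ near $T$, contradicting boundedness. So $h_5(T)\le0$, which is (2). The lower bounds on $T$ follow from (2).

For the upper bounds, note that
$$\omega_0=\int_0^T\frac{F'(x)}{F'(0)}\,dx\ge T+\frac{T^2}{10}.$$
In Case I, (3) gives $\omega_0\le\frac{2(3+s)}{4-s}\le\frac43$, and both claims follow. In Case II, $F(0)\le T|F'(T)|<1$. The equation $Q(0)=s/2$ then gives $\omega_0<2l/(k-1)=4/5$, so $T<3/4$. ∎

Define $w=yF(z^2/y^2)$ on $\{z^2<Ty^2\}$ and $w=0$ elsewhere. It has locally finite energy because $s>-1$.

The upper barrier requires negative values of $x$. Extend $F$ continuously to $[-T^2,T]$ by setting $F'(x)=F'(0)(1+x/5)$ for $x<0$, so that $\chi_5=0$ there. Put
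$$\sigma=T-x,\qquad \Gamma=2\sigma\psi+s\Big(1-\frac\sigma\omega\Big).$$

**Lemma 2.** On $[-T^2,T)$ we have $\sigma\le\omega\le2\sigma$, $\Gamma\ge0$ and $Q\le s/2$.

*Proof.* The inequality $\omega'\le-1$ gives $\omega\ge\sigma$.

For $x\geq0$, the bound $\psi\le1/(x+1)$ gives $\omega\le\sigma+\frac{\sigma^2}{2(1+x)}$. Hence
$$1-\frac\sigma\omega\le\frac\sigma{2+x+T}<\frac12,\qquad 
\Gamma\ge\sigma\Big(\frac2{x+5}-\frac{|s|}{2+x+T}\Big)\ge0 .$$
The last step uses $T\ge1/2$ in Case I and $|s|<1/5$ in Case II.

For $x<0$, we have $((x+5)\omega)'=-(x+5)$, and therefore
$$(x+5)(2\sigma-\omega)=5(2T-\omega_0)+|x|\big(5-2T-\tfrac32|x|\big)\ge0 .$$
Also $\frac d{d\sigma}(\sigma/\omega)\ge-\psi$ and $\frac d{d\sigma}(\sigma\psi)\ge\psi$, so $\Gamma$ increases with $\sigma$. The estimate for $x\ge0$ used only $\psi\geq1/(x+5)$ in the first term of $\Gamma$, so $\Gamma(0^-)\ge0$. Thus $\Gamma\ge0$ throughout.

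Finally, $h_5'<0$ for $x<0$. In Case I this follows from $11+9x+\frac{10\omega}{x+5}\ge11+7x>0$. In Case II it follows from $h_5'\le-14+8|x|+2\omega$, with $|x|<9/16$ and $\omega<3$.

By (1), $h_5(0)=(2l+4)\omega_0\chi_5(0^+)>0$. So $h_5>0$ for $x<0$, and (1) gives $Q'>0$ there. Since $Q$ is continuous at $0$, we conclude that $Q\le s/2$. ∎

We will use the constants
$$\kappa=(k-2-\delta)a,\qquad\theta=(1+\delta)a,\qquad\varepsilon=\frac{(\kappa-1)(\kappa+a)}a=(\kappa-1)(k-1-\delta).$$
In Case I, (2) gives $T\ge\frac{2+\delta}{4-\delta}$, and so $(3-\delta)\frac{2T}{T+5}\ge\frac6{11}$. In Case II, $\frac{2T}{T+5}\ge\frac3{19}$. Using (2) again,
$$\kappa\ge1+\frac{\delta(3/2-\delta)}6\quad\text{(Case I)},\qquad 
\kappa\ge\frac{(4-\delta)(19+22\delta)}{114}\quad\text{(Case II)}. \tag{4}$$
In particular, $\kappa>1$.

## 3. Barriers

### 3.1. Functions with boundary slope one

Let $U(y)>0$ and $t(y)\ge0$ be continuous and piecewise smooth. Put $p=U'$ and $\iota=y/U$, and assume
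$$aUtt'=(1-at^2)p-(1-a)t. \tag{5}$$
This says that $G=TU^2(1+T-Tt^2)$ satisfies $G'=2TUt$. On $\{z^2<G\}$ define
$$W=U F(x),\qquad x=T-\sigma,\qquad \sigma=\frac{G-z^2}{U^2}\in(0,T+T^2],$$
and set $W=0$ elsewhere. The choice $U=y$, $t=1$ gives $w$.

Put $\Xi=\sigma(1-p^2)-2T(1-tp)$. Then $U\partial_yx=2(p\sigma-Tt)$ and $U^2|\nabla x|^2=D-4\sigma\Xi$. Hence
$$|\nabla W|^2=p^2F^2+4p(p\sigma-Tt)FF'+(D-4\sigma\Xi)F'^2, \tag{6}$$
$$U\Delta W=(D-4\sigma\Xi)F''+\Big(Up'+\frac{(k-1)p}\iota\Big)(F+2\sigma F')+2F'\Big[l-p(p\sigma-Tt)-TUt'-\frac{(k-1)Tt}\iota\Big].$$
In particular, $|\nabla W|=1$ where $\sigma=0$. Subtracting the same expressions for $p=t=\iota=1$, at the same value of $x$, gives
$$U\mathcal L[W]=\frac{Q-s/2}F+|F'|\Big\{2(1+T)b+2\Gamma\Xi-(2\sigma-\omega)M-\Big(2\sigma+\frac s2\omega\Big)(1-p^2)\Big\}, \tag{7}$$
where
$$M=Up'+(k-1)\Big(\frac p\iota-1\Big),\qquad b=a\Big[Ut'+(k-1)\Big(\frac t\iota-1\Big)-\delta(tp-1)\Big].$$
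When $t>0$, (5) gives
$$b=\frac pt(1-\theta t^2)+(\kappa+\theta)\frac t\iota-1-\kappa. \tag{8}$$

**Lemma 3.** We have $\mathcal L[W]\le0$ wherever $0\le t\le p\le1$ and
$$b+\frac T2\Big(-M-\frac75(1-p^2)\Big)_+\le0. \tag{9}$$

*Proof.* Since $t\le p$, we have $\Xi\le(\sigma-2T)(1-p^2)$. If $\sigma\le2T$, then $\Gamma\Xi\le0$.

If $\sigma>2T$, then $1<T<6/5$, $s>-3/5$ and $-1.44<x<0$. In that case $\Gamma\le2\sigma/3.56$ and $\sigma-2T\le0.24$, so $2\Gamma\Xi\le0.3\,\sigma(1-p^2)$.

In either case, insert this bound for $2\Gamma\Xi$ into (7). The sum of the last three terms in braces is then bounded by an affine function of $\omega\in[\sigma,2\sigma]$. At $\omega=2\sigma$ this function is nonpositive. At $\omega=\sigma$ it is at most $\sigma(-M-\frac75(1-p^2))$. Now use $\sigma\le T(1+T)$ and $Q\le s/2$. ∎

When $U=y$, the formulas reduce to
$$ayt'=\frac{(1-t)(1+at)}t,\qquad x=\frac{z^2}{y^2}+T^2(t^2-1), \tag{10}$$
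$$b=\frac{(1-t)(1-\kappa t)}t,\qquad \Xi=2T(t-1),\qquad M=0 .$$

### 3.2. The lower barrier

For $y\ge1$, take $U=y$ and solve (10) with $t(1)=a^{-1/2}$. Then $G(1)=0$, and $t$ decreases to $1$ as $y\to\infty$. Call the resulting function $W^-$, extended by zero for $y<1$.

Here $x>0$, $b\ge0$ and $\Xi\ge0$. By (7), $\mathcal L[W^-]\ge0$. By (10), the graphs of $W^-_\lambda$, $\lambda>0$, foliate the region $\{(\mathbf x,\tau):0<\tau<w(\mathbf x)\}$.

### 3.3. The upper barrier

We build $W^+$ from three pieces. Each satisfies (5), (9), and
$$0\le t\le p\le1,\qquad t<1,\qquad\iota\le1. \tag{11}$$

**Outer piece.** For $y\ge1$, take $U=y$ and solve (10) with $t(1)=1/\kappa$. Then $t$ increases to $1$, so $b\le0$ and (9) holds.

**Inner piece.** The middle piece will reach $t=p=0$ at some $y_0\in(0,1)$. For $y\le y_0$, keep $U$ constant and $t=0$. Then $b=-(k-1-\delta)a$ and $M=1-k$. Condition (9) becomes
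$$(1+T)\big(k-\tfrac{12}5\big)\le2(k-1-\delta),$$
which holds by Lemma 1.

**Middle piece when $\varepsilon\ge1/9$.** Take
$$U^2=y^2+\varepsilon(1-y)^2,\qquad t=p/\kappa,\qquad y_0=\frac\varepsilon{1+\varepsilon}.$$
Then $Up'=1+\varepsilon-p^2$, which gives (5). Put $v=\varepsilon(1-y)/y\in[0,1]$. We compute
$$\frac p\iota=1-v,\qquad 1-p^2=\rho v,\qquad \rho=1+\frac{(1-v)(\varepsilon+v)}{\varepsilon+v^2}.$$
In particular, (11) holds.

The quantity $\rho$ is nonincreasing in $\varepsilon$, and
$$(1+\varepsilon)(\varepsilon+v^2)=\varepsilon(1-v)^2+(\varepsilon+v)^2\ge2\sqrt\varepsilon\,(1-v)(\varepsilon+v).$$
Let $\vartheta=\theta/\kappa=\frac{1+\delta}{k-2-\delta}$. It follows that
$$1\le\rho\le1+\frac1\vartheta=\frac{k-1}{1+\delta}, \tag{12}$$
provided $\varepsilon\ge\varepsilon_0$ for some $\varepsilon_0$ with $2\sqrt{\varepsilon_0}/(1+\varepsilon_0)\ge\vartheta$. The following choices work.

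| $\delta$ | upper bound on $\vartheta$ | $\varepsilon_0$ |
|---|---|---|
| $(0,1/2]$ | $3/5$ | $1/9$ |
| $[1/2,4/5]$ | $9/11$ | $0.29$ |
| $(4/5,7/8]$ | $3/5$ | $1/9$ |
| $[7/8,1)$ | $2/3$ | $4/25$ |

For the second row, (4) gives $\varepsilon\ge\delta(\frac32-\delta)(4-\delta)/6$. This function is concave on $[0,1]$ and exceeds $0.29$ at $\delta=1/2$ and $\delta=4/5$. For the fourth row, (4) gives $\kappa>1.04$.

By (8), $b=v(\vartheta\rho-1-\vartheta)$. Also $M\ge v(\rho-k+1)$. So the left side of (9) is at most $v$ times
$$\vartheta\rho-1-\vartheta+\frac T2\Big(k-1-\frac{12}5\rho\Big)_+ .$$
This expression is convex in $\rho$. It vanishes at the right endpoint of (12). At $\rho=1$ it equals $-1+\frac T2(k-\frac{17}5)$, which is negative by Lemma 1. Thus (9) holds.

**Middle piece when $\varepsilon<1/9$.** This cannot occur in Case II. There, (4) gives $\varepsilon\geq0.027\cdot\frac{33}8>\frac19$ if $\delta\le7/8$, and $\varepsilon\geq4/25$ otherwise. In Case I, the concave lower bound above exceeds $1/9$ on $[1/7,4/5]$. Hence $k=5$ and
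$$\delta<\tfrac17,\qquad \tfrac\delta5\le\kappa-1<0.03,\qquad a\ge\tfrac13,\qquad a^2<0.13 .$$

Put $\mu=\kappa+a(1-1/\kappa)$, so that $\kappa+\delta/15\le\mu\le\kappa^2$. For $0\le t\le1/\kappa$, define
$$p=\frac{(1+\kappa)t}{1+\mu t},\qquad \iota=\frac{\mu+at}{\kappa+a},\qquad
\frac{d\log U}{dt}=\frac{ap}{(\kappa+a)(1-p\iota)},\qquad y=\iota U,$$
with $U=1$ at $t=1/\kappa$.

Then (11) holds and $p<1$. The variable $y$ increases from some $y_0>0$ to $1$. As functions of $y$, we have $U'=p$ and $aUt'=(\kappa+a)(1-p\iota)$, which is (5).

By (8),
$$b=-\frac{t\,f_\mu(t)}{(\mu+at)(1+\mu t)},\qquad 
f_m(t)=(1+\kappa)(m+\theta t)(m+at)-(\kappa+\theta)(\kappa+a)(1+mt).$$
The quadratic $f_\kappa$ vanishes at $t=1$ and has leading coefficient at least $2a^2$. Moreover,
$$f_\kappa'(1)=a^2\big[10\delta-2\delta^2-(\kappa-1)(8-7\delta+\delta^2)\big]\le9\delta a^2 .$$
So $f_\kappa\ge-\frac{81}8\delta^2a^2>-\delta/5$ on $[0,1]$. For $m\ge\kappa$,
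$$\partial_mf_m\ge4+\big(\tfrac43-16a^2\big)t>3 .$$
Since $\mu-\kappa\ge\delta/15$, we get $f_\mu>0$, and hence $b\le0$.

Next, $dp/dt=(1+\kappa)\big(1-\frac{\mu p}{1+\kappa}\big)^2$ and $Ut'=(4-\delta)(1-p\iota)$. Therefore
$$M+\tfrac75(1-p^2)\ge(1-p)\big[7(1-0.55p)^2+\tfrac75(1+p)-4\big]\ge0,$$
because the bracket decreases on $[0,1]$ and is positive at $p=1$. Thus (9) holds.

**The upper foliation.** The function $W^+$ is locally $C^{1,1}$ in its positivity set, except that in the last construction $p$ jumps at $y=1$, with $p(1^-)<p(1^+)$. By Lemma 3, $\mathcal L[W^+]\le0$ almost everywhere in that set. Furthermore,
$$\partial_\lambda W^+_\lambda\big|_{\lambda=1}=U|F'|\Big\{2T(1+T-Tt^2-\iota t)-(1-\iota p)(2\sigma-\omega)\Big\}. \tag{13}$$
Since $2\sigma-\omega\le\sigma\le T(1+T-Tt^2)$, condition (11) shows that the expression in braces is at least $T(1-\iota t)>0$.

Also $W^+_\lambda\to w$ as $\lambda\to0$, and $W_\lambda^+\to\infty$ as $\lambda\to\infty$. So the graphs of $W_\lambda^+$ foliate $\{\tau>w(\mathbf x)\}$.

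## 4. Proof of Theorem A

For $\tau>0$, let $X(\mathbf x,\tau)$ be the gradient at $\mathbf x$ of the unique function among $W_\lambda^\pm$ and $w$ whose graph passes through $(\mathbf x,\tau)$. By (6) and $U\geq y$,
$$|X|\le C,\qquad \big||X|^2-1\big|\le C\tau/y. \tag{14}$$

The field $X$ is locally Lipschitz away from the hypersurface swept out by the possible jump of $p$. This includes a neighborhood of the graph of $w$. On both sides of that graph, $\tau=yF(x)$ and (10) determine $x$ and $t$ as locally Lipschitz functions.

Define
$$\Phi=(\Phi',\Phi^\tau)=\tau^s\big(2X,\ |X|^2-1\big).$$
For every $\xi\in\mathbb R^8$,
$$\Phi'\cdot\xi-\Phi^\tau=\tau^s\big(|\xi|^2+1-|\xi-X|^2\big). \tag{15}$$
Differentiating $X(\mathbf x,W_\lambda(\mathbf x))=\nabla W_\lambda(\mathbf x)$ gives $\operatorname{div}\Phi=2\tau^s\mathcal L[W_\lambda^\pm]$ almost everywhere.

The jump hypersurface is the graph of $K(\mathbf x)=W^+_\lambda(\mathbf x)|_{\lambda=y}$. On either side of it, $|X-\nabla K|=\partial_\lambda W^+_\lambda$, so
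$$\Phi\cdot(-\nabla K,1)=\tau^s\big((\partial_\lambda W^+_\lambda)^2-1-|\nabla K|^2\big).$$
Crossing this graph upward decreases $p$, so by (13) it does not increase the flux. Thus, as a measure,
$$\operatorname{div}\Phi\le0\ \text{ in }\{\tau>w\},\qquad \operatorname{div}\Phi\ge0\ \text{ in }\{0<\tau<w\}. \tag{16}$$

Let $v\ge0$ be a finite-energy competitor in a ball $B$, so that $v^\beta-w^\beta\in H_0^1(B)$. Truncation at a large height $N$ increases the energy by at most $N^s|B|$, so we may assume $v$ is bounded.

Choose a smooth cutoff $0\le\zeta(\tau)\le1$ with $\zeta=0$ for $\tau\le\eta$, $\zeta=1$ for $\tau\ge2\eta$, and $|\zeta'|\le2/\eta$. Let $\Psi=\zeta\Phi_j$, where $\Phi_j$ is a mollification of $\Phi$ at scale $1/j\ll\eta$. Put
$$I_j(v)=\int_B\Psi'(\mathbf x,v)\cdot\nabla v-\Psi^\tau(\mathbf x,v).$$
The divergence theorem, applied to $\int_w^v\Psi'\,d\tau\in H_0^1(B)$, gives
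$$I_j(v)-I_j(w)=-\int_B\int_w^v\big(\zeta\operatorname{div}\Phi_j+\zeta'\Phi_j^\tau\big)\,d\tau\,d\mathbf x .$$

By (16), the first term on the right contributes nonnegatively, except within distance $1/j$ of the graph of $w$. There it is bounded, so the error vanishes as $j\to\infty$. By (14), the second term is at most $C\eta^{1+s}\int_By^{-1}$ in absolute value in the limit.

Finally, (15) gives
$$\limsup_j I_j(v)\le\mathcal E(v),\qquad I_j(w)\to\int_B\zeta(w)w^s(|\nabla w|^2+1).$$
Letting $\eta\to0$ yields $\mathcal E(v)\ge\mathcal E(w)$. Hence $(w/\beta)^\beta$ is a minimizing cone. ∎

## 5. Proof of Theorem B

Let $w$ correspond to a minimizing cone in $\mathbb R^3$. We use three known results.

- The singular set of a minimizer in $\mathbb R^d$ has dimension at most $d-3$ [DS1, Theorem 2.3]. For our cone it is therefore contained in $\{0\}$.
- Near regular points, the free boundary is smooth and $w$ is smooth up to it, with $|\nabla w|=1$ there [CT, Theorem 1.1 and Section 2].
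- For $f\in C_c^\infty(\mathbb R^3\setminus\{0\})$, the stability inequality holds [CT, Theorem 1.3]:
$$\int_{\{w>0\}} w^s\Big(|D^2w|^2-\frac{|D^2w\nabla w|^2}{|\nabla w|^2}\Big)f^2\le\int_{\{w>0\}} w^s|\nabla w|^2|\nabla f|^2 .$$

From now on we work on $\Sigma=\{w>0\}\cap\mathbb S^2$ and use spherical derivatives. Put $r=-s=1-\delta$ and
$$q=w^2+|\nabla w|^2,\quad P=\frac{1-q}{2w},\quad H=\nabla^2w+w\,\mathrm{Id},\quad C=(\operatorname{tr}H)\mathrm{Id}-H,\quad Z=C\nabla w .$$
The function $P$ is smooth on $\overline\Sigma$. The equation, together with $\nabla q=2H\nabla w$ and $\operatorname{div}C=0$, gives
$$\Delta w=-2w-rP,\qquad Z=w^{r}\nabla(w^\delta P),\qquad \operatorname{div}Z=2\det H+rwP. \tag{17}$$

**Step 1: $P\ge0$.** Otherwise $w^\delta P$, which vanishes on $\partial\Sigma$, has a negative interior minimum. At that point $Z=0$ and $\operatorname{div}Z\ge0$, so
$$0<rw|P|\le2\det H\le\tfrac12r^2P^2 .$$
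Thus $C$ is invertible, which forces $\nabla w=0$. The same inequalities give $r|P|\ge2w$. This contradicts $|P|=(w^2-1)/2w<w/2$.

Hence $q\le1$ and $w\le1$. Since $\Delta w<0$, we also have $\Sigma\ne\mathbb S^2$.

**Step 2: topology.** The geodesic curvature of the boundary of the zero set is $Z\cdot\nabla w=\delta P\ge0$. By Gauss–Bonnet, each component of the zero set is a disc, and so $\Sigma$ is connected.

Suppose there is only one such disc. It is convex, so $\Sigma$ contains an open hemisphere $S_+=\{\mathbf x\cdot e>0\}$. Green's formula gives
$$0\geq-r\int_{S_+}P\,\mathbf x\cdot e=\int_{\partial S_+}w\ge0 .$$
Thus $P=0$ in $S_+$ and $\Sigma=S_+$. It follows that $w=(\mathbf x\cdot e)_+$.

It remains to exclude the case of at least two discs. Then $\Sigma$ has nonpositive Euler characteristic, so $\int_{\partial\Sigma}\delta P\ge|\Sigma|$. Write $\langle\cdot\rangle$ for the average over $\Sigma$. Integrating the last identity in (17) gives
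$$1\le-2\langle\det H\rangle. \tag{18}$$

**Step 3: stability.** Put $\mathcal A=|H|^2-|H\nabla w|^2/q$ and $L=\delta\langle w^sq\rangle$. Taking radial test functions and using the sharp one-dimensional Hardy constant gives
$$\langle w^s\mathcal A\rangle\le\frac{\delta^2}4\langle w^sq\rangle=\frac{\delta L}4. \tag{19}$$

Let $e$ be a unit vector parallel to $\nabla w$, chosen arbitrarily if $\nabla w=0$. Then $|Ce|^2=|H|^2-|He|^2\le\mathcal A$. Using the Cayley–Hamilton theorem and $q\le1$, we obtain
$$-\det H=|Ce|^2+rP\,C(e,e)\le\mathcal A+rP\sqrt{\mathcal A},\qquad |Z\cdot\nabla w|\le\sqrt{\mathcal Aq}. \tag{20}$$

**Step 4: weighted bounds for $P$.** The integrations by parts below produce no boundary terms, because $\delta>0$. By (17),
$$\langle w^sZ\cdot\nabla w\rangle=\langle w^\delta P(2w+rP)\rangle .$$
Together with (19), (20) and Cauchy–Schwarz, this gives
$$r\langle w^\delta P^2\rangle\le L/2. \tag{21}$$

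We claim that
$$r\langle w^rP^2\rangle\le5L/8. \tag{22}$$
For $r\ge1/2$ this follows from (21), since $w^r\le w^\delta$. For $r<1/2$, use (17) to obtain
$$2\langle w^sP\,Z\cdot\nabla w\rangle=\big\langle w^sP^2(\delta|\nabla w|^2+2w^2+rwP)\big\rangle\ge\Big(\delta-\frac r2\Big)\langle w^sP^2q\rangle+\frac r2\langle w^sP^2\rangle .$$
By (19), (20) and Young's inequality, $r\langle w^sP^2\rangle\le\delta L/(2-3r)$. The weighted AM–GM inequality gives $w^r\le(1-2r)w^s+2rw^\delta$. Hence
$$r\langle w^rP^2\rangle\le\frac L2\Big(1+\frac{r(1-2r)}{2-3r}\Big)\le\frac{5L}8,$$
which proves (22).

Combining (18), (19), (20) and (22), and using $w^s\geq1$ and $r\delta\le1/4$, we obtain
$$1\le L\Big(\frac\delta2+\sqrt{\frac{5r\delta}8}\Big)\le L\Big(\frac9{10}-\frac r2\Big). \tag{23}$$

**Step 5: an upper bound for $L$.** Testing the first equation in (17) with $w^\delta$ and with $w$ gives
$$L=(3-r)\langle w^{2-r}\rangle+r\langle w^\delta P\rangle,\qquad 1=3\langle w^2\rangle+(2+r)\langle wP\rangle .$$
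We have $(1-\frac r3)3^{r/2}\le e^{0.22r}\le1+\frac r4$ and $(3w^2)^{1-r/2}\le(1-\frac r2)3w^2+\frac r2$. Therefore
$$(3-r)\langle w^{2-r}\rangle\le\Big(1+\frac r4\Big)\Big[1-\Big(2-\frac{r^2}2\Big)\langle wP\rangle\Big]\le1+\frac r4-\frac{15}8\langle wP\rangle .$$

Weighted AM–GM also gives $w^\delta\le\delta r^{-2r/\delta}w+r^3$. Since $r^{-r/\delta}\le e$ and $r\delta e^2<15/8$, it follows that
$$rw^\delta-\tfrac{15}8w\le\min\{rw^\delta,r^4\}\le r^2\sqrt{rw^\delta}.$$
Using (21), we conclude that
$$L\le1+\frac r4+r^2\sqrt{L/2}\le1+\frac r4+\frac{r^2}2+\frac{r^2}4L .$$

With (23), this gives $1-\frac{r^2}4\le(\frac9{10}-\frac r2)(1+\frac r4+\frac{r^2}2)$. Rearranging,
$$\frac1{10}\le-\frac{11}{40}r+\frac{23}{40}r^2-\frac14r^3\le\frac3{10}r^2-\frac14r^3\le\frac8{125}.$$
This contradiction proves Theorem B. ∎

## References

[BDG] E. Bombieri, E. De Giorgi, E. Giusti, *Minimal cones and the Bernstein problem*, Invent. Math. 7 (1969).

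[CJK] L. Caffarelli, D. Jerison, C. Kenig, *Global energy minimizers for free boundary problems and full regularity in three dimensions*, Contemp. Math. 350 (2004).

[CT] M. Carducci, G. Tortone, *Smoothness and stability in the Alt–Phillips problem*, arXiv:2507.10336.

[CT2] M. Carducci, G. Tortone, *Uniqueness of the blow-up for some Alt–Phillips cones*, arXiv:2606.17015.

[DJ] D. De Silva, D. Jerison, *A singular energy minimizing free boundary*, J. Reine Angew. Math. 635 (2009).

[DP] G. De Philippis, E. Paolini, *A short proof of the minimality of Simons cone*, Rend. Semin. Mat. Univ. Padova 121 (2009).

[DS1] D. De Silva, O. Savin, *The Alt–Phillips functional for negative powers*, arXiv:2203.07123.

[DS2] D. De Silva, O. Savin, *Compactness estimates for minimizers of the Alt–Phillips functional of negative exponents*, arXiv:2211.00553.

[F] A. Farah, *A degenerate one-phase free boundary problem arising from the Alt–Phillips equation for negative powers*, arXiv:2607.17009.

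[FR] X. Fernández-Real, *Classification of blow-ups for the Alt–Phillips problem in three dimensions*, arXiv:2606.00538.

[JS] D. Jerison, O. Savin, *Some remarks on stability of cones for the one-phase free boundary problem*, Geom. Funct. Anal. 25 (2015).

[O] OpenAI, *The critical dimension for one-phase Bernoulli minimizers*, preprint (2026), github.com/openai/math.

[SY] O. Savin, H. Yu, *Stable and minimizing cones in the Alt–Phillips problem*, arXiv:2502.18192.
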